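\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\hn}{\mathcal H^{N-1}}
\newcommand{\Om}{\Omega}
\newcommand{\OB}{\overline\Omega_B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eb}{\mathcal E^{el}}
\newcommand{\dEb}{\dot{\mathcal E}^{el}}
\newcommand{\Es}{\mathcal E^s}
\newcommand{\as}{\mathcal A}
\newcommand{\ts}{\mathcal T}
\newcommand{\qs}{\mathcal Q}
\newcommand{\tb}{\mathbf T}
\newcommand{\rb}{\mathbf R}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\tsub}{\mathrel{\widetilde\subset}}
\newcommand{\res}{\mathbin{\llcorner}}
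\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}}

\title[Finite element approximation of crack growth in any dimension]
{Discontinuous finite element approximation of quasistatic crack growth
in any dimension, in finite and linearized elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Giacomini and Ponsiglione discretized quasistatic brittle fracture by
discontinuous affine elements on adaptive triangulations, and proved
convergence in the plane along specially selected sequences of parameters.
We prove convergence, up to subsequences, in every dimension and for all
vanishing time steps and mesh sizes. If the adaptivity parameter tends to
zero, at any rate, the limit is an evolution in the sense of Dal Maso,
Francfort and Toader. Otherwise it is an exact evolution for an effective
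toughness, which we estimate. The result holds also in linearized
elasticity, thanks to a logarithmic Korn inequality for cracked bodies.
In particular, quasistatic crack growths exist in linearly elastic
polyhedral bodies of any dimension.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The purpose of this paper is to determine the limits of a discontinuous
finite element scheme for the quasistatic growth of brittle cracks, with no
restriction on the dimension or on the relative size of the discretization
parameters. We work in the variational theory of Francfort and Marigo
\cite{FM}, where the crack path is selected by minimizing the sum of an
elastic energy and a surface energy.

The first existence results for this theory, due to Dal Maso and Toader
\cite{DMT} and to Chambolle \cite{Ch}, concern planar cracks with a bounded
number of components. General cracks in any dimension were treated by
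Francfort and Larsen \cite{FL} for anti-planar shear, and by Dal Maso,
Francfort and Toader \cite{DMFT} for finite elasticity. In linearized
elasticity existence was proved by Friedrich and Solombrino \cite{FS} in
dimension two. Their proof rests on the piecewise Korn inequality of
Friedrich \cite{F}, which is available only in the plane (see the
discussion in \cite{L}).

To fix ideas, let $\Om\subseteq\R^N$ be a polyhedral body. A deformation $u$
which jumps on a crack $\Gamma$ has energy
$$
\Eb(t)(u)+\Es(\Gamma),\qquad \Es(\Gamma):=\int_\Gamma k(x,\nu)\,d\hn ,
$$
where the elastic energy $\Eb(t)$ controls $\nabla u$ in finite elasticity,
and only its symmetric part $e(u)$ in linearized elasticity. A quasistatic
evolution driven by a boundary datum $g(t)$ is a map
$t\mapsto(u(t),\Gamma(t))$ satisfying {\it irreversibility}, {\it static
equilibrium} and {\it nondissipativity} (Definition \ref{defqse}).

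Giacomini and Ponsiglione \cite{GP1,GP} discretize this problem for $N=2$ by
means of the adaptive triangulations of Negri \cite{N}. A regular
triangulation of size $\eps$ is refined using one movable vertex on each
edge, kept at relative distance at least $a$ from the endpoints. At time
steps of length $\delta$ one minimizes the energy over these triangulations
and over the piecewise affine, possibly discontinuous, deformations. The main
result of \cite{GP} (Theorem 7.1 there) asserts that {\it there exist}
sequences $\delta_n,\eps_n,a_n\to0$ along which the discrete evolutions
converge to an evolution in the sense of \cite{DMFT}. These sequences come
from a diagonal argument, in which $\delta_n$ and $\eps_n$ are taken small
depending on $a_n$ in an unspecified way. For fixed $a$ only an approximate
evolution is obtained \cite[Remark 7.3]{GP}.

Among later results, Fraternali, Negri and Ortiz \cite{FNO} prove
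$\Gamma$-convergence of an adaptive discretization of the static problem in
dimension three. Crismale, Friedrich and Seutter \cite{CFS} prove
convergence of an evolutionary scheme based on continuous adaptive elements
in planar linearized elasticity, and Duong and Friedrich \cite{DF} treat the
phase field approximation of the same planar model.

Our main result (Theorem \ref{mainthm}) holds for every $N\ge2$, in finite
and in linearized elasticity. Let $\delta_n\to0$, $\eps_n\to0$ and
$a_n\in\,]0,\frac12]$ be {\it arbitrary}. Then, up to a subsequence
independent of $t$, the following facts hold.
\begin{itemize}
\item[(a)] The discrete evolutions converge to a quasistatic evolution with
a toughness $k_\infty$ which depends only on $k$ and on the triangulations.
The elastic energies and the surface energy measures converge at every time.
\item[(b)] If $a_n\to0$, then $k_\infty=k$. In general, with
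$a:=\liminf_na_n$, we have $k\le k_\infty\le(1+Ca^2)k$. If $k$ is isotropic,
$a^2$ can be replaced by $a^3$, and this order is optimal.
\end{itemize}
For $N=2$ the scheme is that of \cite{GP}. For $N\ge3$ in linearized
elasticity, to our knowledge even the existence of the limit evolution is
new. As in \cite{GP}, the body is polyhedral and the bulk energy has
polynomial growth, so the non-interpenetration model of \cite{DML} is not
covered.

The main difficulty is the passage to the limit in the static equilibrium.
Following the {\it transfer of jump} of \cite{FL}, one has to complete the
discrete crack, at small cost, to a surface which locally separates the
body. This is usually done with the coarea formula, and here there are two
obstacles.

First, there is no coarea formula for $e(u)$. We show that
$\nabla\log(1+|u|)$ is nevertheless bounded in $L^1$ in terms of the energy
(Theorem \ref{korn}). This is a quantitative relative of the embedding of
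$GSBD^2$ in $(GBV)^N$ proved in \cite{F}, but our proof does not use the
planar theory. It combines rigidity along segments, as in Chambolle, Conti
and Francfort \cite{CCF}, the Korn inequality for small cracks of Cagnetti,
Chambolle and Scardia \cite{CCS}, and a count of the chords cut out by the
crack according to their length, an idea used for sets of finite perimeter by
Cheeger, Kleiner and Naor \cite{CKN}.

Second, the separating surface must consist of faces of a triangulation whose
simplices degenerate as $a\to0$. We construct it with estimates which do not
depend on the shape of the simplices (Lemma \ref{separation}). The limit crack
is then defined as the set where separation costs nothing. This is a finite
element version of the $\sigma$-convergence of \cite{GP3}.

The paper is organized as follows. Section \ref{prel} contains the notation
and the known results we need, and Section \ref{model} describes the
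continuous models. In Section \ref{seckorn} we prove the logarithmic Korn
inequality. Section \ref{fem} is devoted to the finite element space and to the
effective toughness, and Section \ref{sectransfer} to the transfer of jump. In
Section \ref{discrete} we construct the discrete evolutions. The main theorem is
proved in Section \ref{approx}, and Section \ref{convex} deals with strictly
convex energies.

\section{Notation and preliminaries}
\label{prel}

\head{Basic notation.}
Throughout, $N\ge2$ and $p>1$. We use the following notation:
\begin{itemize}
\item[-] $|E|$ is the Lebesgue measure of $E$, $\mathring E$ its interior,
$\chi_E$ its characteristic function, and $\partial^*E$ its reduced boundary in
$\R^N$;
\item[-] $A\tsub B$ means $\hn(A\setminus B)=0$;
\item[-] $B_r(x)$ is an open ball, $B_r:=B_r(0)$, and $\omega_{N-1}$ is the
volume of the unit ball of $\R^{N-1}$;
\item[-] $H_{x,\nu}:=\{y:(y-x)\cdot\nu>0\}$ for $\nu\in S^{N-1}$;
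\item[-] a {\it rigid motion} is an affine map $b:\R^N\to\R^N$ with
skew-symmetric gradient, so that $(b(x)-b(y))\cdot(x-y)=0$.
\end{itemize}
We often use the following elementary fact. If $U$ is bounded and convex,
$E\subseteq U$, $|E|\ge c|U|>0$, and $f$ is a polynomial of degree at most two,
then
\begin{equation}
\label{poly}
\sup_U|f|\le\frac{C}{|E|}\int_E|f|\,dx,
\end{equation}
with $C$ depending only on $c$ and on the dimension.

\head{The spaces $GSBV$ and $GSBD$.}
We refer to \cite{AFP,DMFT} and to \cite{DM} for the definitions. We denote by
$S(u)$ the set of points where $u$ has two different one-sided approximate
limits, by $\nabla u$ the approximate gradient, and by $e(u)$ the approximate
symmetric gradient. The space $GSBV^p(U)$, respectively $GSBD^p(U)$, consists of
the maps $u:U\to\R^N$ of class $GSBV$, respectively $GSBD$, such that
$\hn(S(u))<+\infty$ and $\nabla u\in L^p$, respectively $e(u)\in L^p$.

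These are vector spaces, and $GSBV^p\subseteq GSBD^p$. Their elements have
rectifiable jump sets and one-sided traces on rectifiable sets and on Lipschitz
boundaries, and can be glued along Lipschitz boundaries. By the slicing theorems
of \cite{DM}, if $u\in GSBD^p(\R^N)$, then for a.e.\ pair $(x,y)$ such that
$[x,y]\cap S(u)=\emptyset$
\begin{equation}
\label{slice}
|(u(x)-u(y))\cdot(x-y)|\le|x-y|\int_{[x,y]}|e(u)|\,d\mathcal H^1 .
\end{equation}

The following result is proved in \cite{CCS}, together with the existence of
$\nabla v$ a.e.\ for $v\in GSBD^p$.

\begin{theorem}
\label{ccs}
Let $U$ be an open ball, cube or simplex of diameter $\ell$, and let
$v\in GSBD^p(U)$. There exist a set $\omega\subseteq U$ and a rigid motion $b$
such that
$$
|\omega|\le C\,\hn(S(v))^{\frac N{N-1}},\qquad
\int_{U\setminus\omega}\big(|\nabla v-\nabla b|^p+\ell^{-p}|v-b|^p\big)\,dx
\le C\int_U|e(v)|^p\,dx .
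$$
\end{theorem}

The change of variables $v\mapsto A^Tv(A\,\cdot+x_0)$ shows that $C$ depends only
on $N$, $p$, and on a bound for the ratio between $\ell$ and the inradius of $U$.

The next theorem is due to Chambolle and Crismale \cite{CC}, and its last
assertion to Ambrosio \cite{A}.

\begin{theorem}
\label{compact}
Let $U$ be open and bounded, and let $u_n\in GSBD^p(U)$ be such that
$\|e(u_n)\|_p+\hn(S(u_n))$ is bounded. Up to a subsequence, there exist a set
$Z\subseteq U$ of finite perimeter in $U$ and $u\in GSBD^p(U)$, with $u=0$ on $Z$,
such that
$$
|u_n|\to+\infty\ \text{ a.e.\ in }Z,\qquad u_n\to u\ \text{ a.e.\ in }U\setminus Z,
\qquad e(u_n)\weak e(u)\ \text{ in }L^p(U\setminus Z),
$$
and $\hn(S(u)\cup(U\cap\partial^*Z))\le\liminf_n\hn(S(u_n))$. If moreover
$u_n\in GSBV^p(U)$ and $\|\nabla u_n\|_p+\|u_n\|_1$ is bounded, then $|Z|=0$,
$u\in GSBV^p(U)$ and $\nabla u_n\weak\nabla u$ in $L^p(U)$.
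\end{theorem}

\section{The quasistatic crack growth in finite and linearized elasticity}
\label{model}

Let $\Om\subseteq\R^N$ be a bounded open polyhedral set with Lipschitz boundary.
The brittle part $\Om_B$ is the interior of a finite union of $N$-simplices
contained in $\overline\Om$. The Neumann part $\partial_N\Om$ of the boundary is
closed and polyhedral, and $\partial_D\Om:=\partial\Om\setminus\partial_N\Om$.

\head{Cracks and surface energy.}
A {\it crack} is a rectifiable set $\Gamma\tsub\OB\setminus\partial_N\Om$ with
$\hn(\Gamma)<+\infty$; we denote its unit normal by $\nu_\Gamma$. If $\kappa$ is a
Borel function on $\OB\times S^{N-1}$, even in the second variable, we set
$$
\Es_\kappa(\Gamma):=\int_\Gamma\kappa(x,\nu_\Gamma)\,d\hn,\qquad \Es:=\Es_k .
$$
The toughness $k:\OB\times\R^N\to\R$ of the material is continuous, $k(x,\cdot)$ is
a norm, and $K_1|\nu|\le k(x,\nu)\le K_2|\nu|$ with $K_1>0$.

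\head{The elastic energy.}
We treat two models at the same time. In both, $W$ is a Carath\'eodory function,
of class $C^1$ in its second variable.

(F) {\it Finite elasticity}, as in \cite{DMFT,GP}. Here $q>1$, $\D u:=\nabla u$,
$X:=GSBV^p(\Om)\cap L^q$, $V:=W^{1,p}(\Om;\R^N)\cap L^q$, and
$$
\Eb(t)(u):=\int_\Om W(x,\nabla u)\,dx-\int_\Om F(t,x,u)\,dx
-\int_{\partial_S\Om}G(t,x,u)\,d\hn .
$$
The function $W(x,\cdot)$ is quasiconvex, and
$c|\xi|^p-b_0(x)\le W(x,\xi)\le C|\xi|^p+b_0(x)$ with $b_0\in L^1(\Om)$. The closed
set $\partial_S\Om\subseteq\partial_N\Om\setminus\OB$ lies in the boundary of a
Lipschitz open set $\Om_S\subseteq\Om\setminus\OB$, and the trace operator from
$W^{1,p}(\Om_S)$ to $L^r(\partial\Om_S)$ is compact. The potentials $F$ and $G$ of
the applied forces have growth $q$ and $r$ and satisfy the assumptions of
\cite[Section 3]{DMFT}, recalled in \cite[Section 3]{GP}. We use them only
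through properties (E1)--(E3) below. If $S(u)\tsub\OB$, we identify $u$ with the
element $(\nabla u,u,u|_{\partial_S\Om})$ of $Y:=L^p\times L^q\times L^r$.

(L) {\it Linearized elasticity} without applied forces, as in \cite{FS}. Here
$\D u:=e(u)$, $X:=GSBD^p(\Om)$, $V:=W^{1,p}(\Om;\R^N)$, and
$$
\Eb(t)(u):=\int_\Om W(x,e(u))\,dx,
$$
where $W(x,\cdot)$ is convex and $c|\xi|^p\le W(x,\xi)\le C|\xi|^p$ on symmetric
matrices. We associate with $u$ the element $e(u)$ of $Y:=L^p$.

We say that $u_n\to u$ {\it strongly in} $X$ if $u_n\to u$ in measure,
$\D u_n\to\D u$ in $L^p$ and, in case (F), $u_n\to u$ in $L^q$. We say that
$u_n\weak u$ {\it weakly in $X$, with escape set $Z$}, if
$\|\D u_n\|_p+\hn(S(u_n))$ is bounded, $\|u_n\|_q$ is bounded in case (F),
$u=0$ on $Z$, and the convergences of Theorem \ref{compact} hold, with convergence
in measure in place of convergence a.e. In case (F) the escape set is
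negligible, and this is the weak convergence in $GSBV^p_q$ used in \cite{GP}. In
case (L) it accounts for pieces which break off and move to infinity.

In both cases $\Eb(t)$ is defined on the separable space $Y$ and has the following
properties.
\begin{itemize}
\item[(E1)] $\Eb(t)$ is of class $C^1$. Its differential $\partial\Eb(t)(y)$ is
continuous in $(t,y)$ and bounded on bounded sets. If $(y_n)$ is bounded and
$y_n'\to0$, then $\partial\Eb(t)(y_n+y_n')-\partial\Eb(t)(y_n)\weak0$.
\item[(E2)] $\Eb(t)(y)=\Eb(0)(y)+\int_0^t\dEb(s)(y)\,ds$. On each bounded subset of
$Y$, the supremum and the Lipschitz constant of $|\dEb(s)|$ and $\dEb(s)$ are
bounded by an integrable function of $s$.
\item[(E3)] On $\{u\in X:S(u)\tsub\OB\}$ the sublevels of $\Eb(t)$ are bounded in $Y$,
uniformly in $t$. On the same set, $\Eb(t)$ is lower semicontinuous and $\dEb(t)$
is continuous along weakly convergent sequences.
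\end{itemize}
For (F) see \cite[Theorem 2.8, Section 3 and Lemma 4.9]{DMFT}. For (L) we have
$\dEb=0$, (E1) holds for the same reasons, and (E3) follows from convexity, since
$W\ge0=W(x,0)$.

\head{Quasistatic evolutions.}
For $g\in V$, $u\in X$ and $\Gamma\subseteq\R^N$ we set
$$
S^g(u):=S(u)\cup\{x\in\partial_D\Om:u(x)\ne g(x)\},\qquad
AD(g,\Gamma):=\{u\in X:S^g(u)\tsub\Gamma\},
$$
where boundary values are traces. We fix a boundary datum
$g\in W^{1,1}([0,T];V)$, and define the power of the external forces by
$$
\mathcal P(t,u):=\langle\partial\Eb(t)(u),\dot g(t)\rangle+\dEb(t)(u).
$$

\begin{definition}
\label{defqse}
A {\it quasistatic evolution} with toughness $\kappa$, boundary datum $g$ and
preexisting crack $\Gamma^0$ is a map $t\mapsto(u(t),\Gamma(t))$, where $\Gamma(t)$
is a crack and $u(t)\in AD(g(t),\Gamma(t))$, such that, setting
$E(t):=\Eb(t)(u(t))+\Es_\kappa(\Gamma(t))$, the following conditions hold:
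\begin{itemize}
\item[(1)] $E(0)\le\Eb(0)(v)+\Es_\kappa(\Gamma)$ for all cracks $\Gamma$ with
$\Gamma^0\tsub\Gamma$ and all $v\in AD(g(0),\Gamma)$;
\item[(2)] {\it irreversibility}: $\Gamma^0\tsub\Gamma(s)\tsub\Gamma(t)$ for $s\le t$;
\item[(3)] {\it static equilibrium}: $E(t)\le\Eb(t)(v)+\Es_\kappa(\Gamma)$ for all
$t$, all cracks $\Gamma$ with $\Gamma(t)\tsub\Gamma$ and all $v\in AD(g(t),\Gamma)$;
\item[(4)] {\it nondissipativity}: $E(t)=E(0)+\int_0^t\mathcal P(s,u(s))\,ds$ for
all $t$.
\end{itemize}
\end{definition}

We need two facts about the power. The argument for the second is that of
\cite[Lemma 4.11]{DMFT}.

\begin{lemma}
\label{power}
{\rm(a)} For every $y\in Y$ the function $t\mapsto\Eb(t)(y+g(t))$ is absolutely
continuous. It has derivative $\mathcal P(t,y+g(t))$ outside a negligible set of
times which does not depend on $y$.

{\rm(b)} Let $u_n\weak u$ weakly in $X$, with $S(u_n)\tsub\OB$ and
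$\Eb(t)(u_n)\to\Eb(t)(u)$. Then $\D u_n\weak\D u$ in $L^p(\Om)$, and
$\langle\partial\Eb(t)(u_n),v\rangle\to\langle\partial\Eb(t)(u),v\rangle$ for every
$v\in V$.
\end{lemma}

\begin{proof}
Absolute continuity follows from (E1) and (E2). By (E2) and the separability of $Y$,
almost every $t$ is a Lebesgue point of $\dot g$ and of all the functions
$s\mapsto\dEb(s)(y')$, $y'\in Y$. At such a $t$, split the increment as
$$
\big[\Eb(s)(y+g(s))-\Eb(s)(y+g(t))\big]+\int_t^s\dEb(\tau)(y+g(t))\,d\tau
$$
and use the continuity of $\partial\Eb$. This proves (a).

As for (b), in case (L) lower semicontinuity on $\Om\setminus Z$ and the convergence
of the energies give $e(u_n)\to0$ in $L^p(Z)$. Hence $\D u_n\weak\D u$ in $L^p(\Om)$
in both cases. By (E3) in case (F), and by convexity in case (L), for $\sigma>0$ we
get
$$
\Eb(t)(u+\sigma v)-\Eb(t)(u)\le\liminf_n\big[\Eb(t)(u_n+\sigma v)-\Eb(t)(u_n)\big].
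$$
Divide by $\sigma$ and let $\sigma\to0$. The mean value theorem and the last property
in (E1) give
$\langle\partial\Eb(t)(u),v\rangle\le\liminf_n\langle\partial\Eb(t)(u_n),v\rangle$.
We conclude by replacing $v$ with $-v$.
\end{proof}

\section{A logarithmic Korn inequality}
\label{seckorn}

A crack may cut the body into many pieces which rotate independently, so $e(w)$ does
not control $\nabla w$. The following estimate requires no smallness of the crack.

\begin{theorem}
\label{korn}
Let $B\subseteq\R^N$ be a ball. There exists $C=C(N,p,B)$ such that
$$
\int_B\frac{|\nabla w|}{1+|w|}\,dx\le C\big(1+\hn(S(w))\big)
$$
for every $w\in GSBD^p(B)$ with $\|e(w)\|_p\le1$.
\end{theorem}

\begin{proof}
Extend $w$ by zero, let $J$ be the jump set of the extension, and let $M:=1+\hn(J)$.
Fix $\alpha\in\,]\frac1p,1[$. For $j\ge0$ let $\qs_j$ be the family of dyadic cubes of
side $\ell_j:=2^{-j}$. When a cube $Q$ is under consideration, $\ell=\ell(Q)$ denotes
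its side. Three constants $\theta$, $K$, $\beta$ will be chosen in this order,
depending only on $N$ and $p$.

We say that a pair $(x,y)$ is {\it free} if $[x,y]\cap J=\emptyset$, and that it is
{\it $j$-linked} if
$$
|(w(x)-w(y))\cdot(x-y)|\le\ell_j^{2-\alpha}.
$$
Let $U$ be a cube of side $s$. Since projections do not increase $\hn$, and by
\eqref{slice} and Chebyshev's inequality,
\begin{align}
\label{blocked}
|\{(x,y)\in U^2\text{ not free}\}|&\le Cs^{N+1}\hn(J\cap U),\\
\label{unlinked}
|\{(x,y)\in U^2\text{ free but not $j$-linked}\}|&\le
Cs^{N+2}\ell_j^{\alpha-2}\int_U|e(w)|\,dx .
\end{align}
A cube $Q\in\qs_j$ is {\it good} if the pairs in $Q^2$ which are not $j$-linked have
measure at most $\theta|Q|^2$.

\step{Step 1. If $\theta$ is small, for every good cube $Q$ there are a rigid motion
$b_Q$ and a set $G_Q\subseteq Q$ such that}
\begin{equation}
\label{good}
|G_Q|\ge\tfrac{19}{20}|Q|,\qquad |w-b_Q|\le C\ell^{1-\alpha}\ \text{ on }G_Q .
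\end{equation}
Take $N+1$ subcubes of $Q$ of side $c\ell$ such that any points $y_0,\dots,y_N$, one in
each, span a simplex of volume at least $c\ell^N$. Choose the $y_i$ at random. The
probability that two of them are not $j$-linked is at most $C\theta$, and so is the
expected fraction of points of $Q$ which fail to be $j$-linked to some $y_i$. For small
$\theta$ we can therefore fix pairwise $j$-linked points $y_i$ such that the set $G_Q$
of points $j$-linked to all of them has measure at least $\frac{19}{20}|Q|$.

Let $f$ be the affine map with $f(y_i)=w(y_i)$. By polarization
$|e(f)|\le C\ell^{-\alpha}$, so the rigid motion $b_Q:=f-e(f)(\cdot-y_0)$ satisfies
$|w(y_i)-b_Q(y_i)|\le C\ell^{1-\alpha}$. For $x\in G_Q$ and every $i$, the quantity
$$
(w(x)-b_Q(x))\cdot(x-y_i)=(w(x)-w(y_i))\cdot(x-y_i)+(w(y_i)-b_Q(y_i))\cdot(x-y_i)
$$
is thus bounded by $C\ell^{2-\alpha}$. The same holds for
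$(w(x)-b_Q(x))\cdot(y_i-y_0)$, and \eqref{good} follows.

\step{Step 2. Quiet cubes.}
We call {\it chords} the connected components of the sets $l\setminus J$, where $l$ is a
line. Let $\rho(x,\xi)\in\,]0,+\infty]$ be the length of the chord through $x$ with
direction $\xi\in S^{N-1}$. On each line the number of bounded chords does not exceed
the number of points of $J$. Hence, by the area formula,
\begin{equation}
\label{chords}
\int_{\R^N}\frac{dx}{\rho(x,\xi)}\le\int_{\xi^\perp}\#\big(J\cap(y+\R\xi)\big)\,d\hn(y)\le M
\qquad\text{for every }\xi .
\end{equation}
We endow $S^{N-1}$ with the uniform probability measure. Let $Q^*$ be the cube
concentric with $Q$ of side $4K\ell$. We say that $Q$ is {\it quiet} if
\begin{equation}
\label{quiet}
|\{(x,\xi)\in Q^*\times S^{N-1}:\rho(x,\xi)\le2K\ell\}|\le\beta\ell^N,\qquad
\int_{Q^*}|e(w)|^p\,dx\le\beta\ell^{N-\alpha p}.
\end{equation}
The cubes $Q^*$ of one generation have bounded overlap, and the sum of $\ell_j^{-1}$ over
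the indices with $2K\ell_j\ge\rho$ is at most $4K/\rho$. By \eqref{chords}, and since
$\alpha p>1$, we obtain
\begin{equation}
\label{packing}
\sum_{Q\text{ not quiet}}\ell(Q)^{N-1}\le
C_{K,\beta}\sum_{j\ge0}\Big(\ell_j^{-1}|\{\rho\le2K\ell_j\}|+\ell_j^{\alpha p-1}\Big)
\le C_{K,\beta}\,M .
\end{equation}

\step{Step 3. If $K$ is large and $\beta$ is small, every good and quiet cube
$Q\in\qs_j$, $j\ge1$, has a ``parent'': a good cube $Q'\in\qs_{j-1}$ with
$Q'\subseteq Q^*$ and}
\begin{equation}
\label{parent}
|b_Q-b_{Q'}|\le C\ell^{1-\alpha}\quad\text{on }Q .
\end{equation}
By \eqref{unlinked} and \eqref{quiet}, the free pairs in $(Q^*)^2$ which are not
$j$-linked have measure at most $C_K\beta^{1/p}\ell^{2N}$. Once $K$ is fixed, we choose
$\beta\le\frac1{100}$ so that this is at most $\frac1{100}\ell^{2N}$.

We first count the cubes $Q'\in\qs_{j-1}$ in $Q^*$ which are not good. If
$(x,y)\in(Q')^2$ is not free, then $x$ lies within distance $2\sqrt N\ell$ of an endpoint
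of its chord in the direction of $y-x$. On each line at most $C$ chords longer than
$2K\ell$ meet $Q^*$. So, for each direction, the points of $Q^*$ which lie on such a
chord within distance $2\sqrt N\ell$ of an endpoint have measure at most $CK^{N-1}\ell^N$.
Shorter chords are controlled by \eqref{quiet}. In polar coordinates we find that the
non-free pairs in all the sets $(Q')^2$ have total measure at most $CK^{N-1}\ell^{2N}$,
with $C=C(N)$. Since $j$-linked pairs are $(j-1)$-linked, at most $C\theta^{-1}K^{N-1}$ of
the cubes $Q'$ are not good.

Let $\Pi:=\{(x,y):x\in Q,\ |x-y|<K\ell\}$, and let $\mathcal F$ be the family of cubes of
$\qs_{j-1}$ at distance less than $K\ell$ from $Q$. We fix $K$ so large that
$|B_{K\ell}|\ge\ell^N$, the cubes of $\mathcal F$ lie in $Q^*$ and have total volume at
most $2|B_{K\ell}|$, and those which are not good have total volume at most
$\frac1{20}|B_{K\ell}|$.

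If $\rho(x,\xi)>2K\ell$, one of the two segments $[x,x\pm K\ell\xi]$ misses $J$. Hence at
least a fraction $\frac{1-\beta}2$ of $\Pi$ consists of free pairs. Discard those which
are not $j$-linked, those with $x\notin G_Q$, those with $y$ in a cube which is not good,
and those with $y\in Q'\setminus G_{Q'}$ for a good $Q'$. The remaining fraction is at least
$$
\tfrac{1-\beta}2-\tfrac1{100}-\tfrac1{20}-\tfrac1{20}-\tfrac2{20}\ge\tfrac14 .
$$
Therefore, for some good $Q'\in\mathcal F$, the $j$-linked pairs in $G_Q\times G_{Q'}$ have
measure at least $\frac18|Q||Q'|$. On these pairs, by \eqref{good}, the polynomial
$$
(b_Q(x)-b_{Q'}(y))\cdot(x-y)=(b_Q(x)-b_{Q'}(x))\cdot(x-y)
$$
is bounded by $C\ell^{2-\alpha}$. By \eqref{poly} such a bound holds on all of $Q\times Q'$.
Letting $y$ vary in $Q'$ we get \eqref{parent}.

\step{Step 4. For every $j$ there is a set $X_j$ with $|X_j|\le CM\ell_j$ such that, if
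$x\notin X_j$, the cube $Q\in\qs_j$ containing $x$ is good and}
\begin{equation}
\label{start}
|\nabla w(x)-\nabla b_Q|+\ell^{-1}|w(x)-b_Q(x)|\le C\ell^{-\alpha}.
\end{equation}
Set $d_Q:=\ell\,\hn(J\cap\mathring Q)+\ell^{\alpha p}\int_Q|e(w)|^p\,dx$, so that
$\sum_{Q\in\qs_j}d_Q\le M\ell_j$. Fix a small $c>0$ and put in $X_j$ the cubes with
$d_Q>c|Q|$. The other cubes are good, by \eqref{blocked} and \eqref{unlinked}. In each of
them, Theorem \ref{ccs} and Chebyshev's inequality give a rigid motion $b$ such that
$|\nabla w-\nabla b|+\ell^{-1}|w-b|\le\ell^{-\alpha}$ outside a set of measure at most
$Cd_Q\le\frac14|Q|$. We add this set to $X_j$. By \eqref{good} and \eqref{poly} we have
$|b-b_Q|\le C\ell^{1-\alpha}$ on $Q$, and \eqref{start} follows.

\step{Step 5. Conclusion.}
For a.e.\ $x\in B$ let $j(x)$ be the least $j$ such that $x\notin X_j$. Then
$|\{x\in B:j(x)=j\}|\le CM\ell_j$. Start from the cube of $\qs_{j(x)}$ containing $x$ and
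pass to successive parents, until a good cube $R=R(x)$ is reached which is not quiet or
belongs to $\qs_0$. The cube of generation $i$ in this chain lies within distance $C\ell_i$
of $x$. By \eqref{parent}, in passing to its parent the value of the rigid motion at $x$
changes by at most $C\ell_i^{1-\alpha}$, and its gradient by at most $C\ell_i^{-\alpha}$.
Summing the two geometric series and using \eqref{start}, we get
$$
|w(x)-b_R(x)|\le C,\qquad|\nabla w(x)-\nabla b_R|\le C\ell_{j(x)}^{-\alpha}.
$$
Moreover $x$ belongs to the ball $B(R)$ concentric with $R$ of radius $C\ell(R)$. Hence
$$
\int_B\frac{|\nabla w|}{1+|w|}\,dx\le CM\sum_{j\ge0}\ell_j^{1-\alpha}
+C\sum_R\int_{B(R)}\frac{|\nabla b_R|}{1+|b_R|}\,dx .
$$
By the normal form of skew-symmetric matrices, there is an affine subspace $\Sigma$ of
codimension two such that $|b_R(x)|\ge c|\nabla b_R|\operatorname{dist}(x,\Sigma)$. So the
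integral over $B(R)$ is at most $C\ell(R)^{N-1}$. Only boundedly many cubes $R\in\qs_0$
occur, and the others are summed by \eqref{packing}.
\end{proof}

\section{The finite element space and the effective toughness}
\label{fem}

\head{Adaptive triangulations.}
Fix $0<c_1<c_2$. A triangulation is a finite family of closed $N$-simplices, any two of
which are disjoint or meet in a common face. It is {\it regular of size $\eps$} if each
simplex contains a ball of diameter $c_1\eps$ and has diameter at most $c_2\eps$. For each
$\eps$ under consideration we fix a regular triangulation $\rb_\eps$ of $\overline\Om$,
whose simplices we call {\it cells}. We assume that $\OB$ is a union of cells and that
$\partial_N\Om$ is a union of faces. Unless otherwise stated, faces have dimension $N-1$.

Let $a\in\,]0,\frac12]$. In every face $F$ of $\rb_\eps$ of dimension $0,\dots,N$, with
barycenter $x_F$, choose an {\it adaptive vertex}
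$$
z_F\in 2a\,x_F+(1-2a)F .
$$
On an edge $[x,y]$ this means $z_F=tx+(1-t)y$ with $t\in[a,1-a]$. The simplices with
vertices $z_{F_0},\dots,z_{F_N}$, where $F_0\subsetneq\dots\subsetneq F_N$, form a
triangulation. We denote by $\ts_{\eps,a}$ the family of all these triangulations. If $N=2$
we may instead take for $\ts_{\eps,a}$ the family of \cite{GP}, in which each cell is divided
into four triangles by the adaptive vertices of its edges. Both families have the following
properties.
\begin{itemize}
\item[(T1)] Each cell is divided into at most $(N+1)!$ simplices.
\item[(T2)] Let $\tb_1,\dots,\tb_m\in\ts_{\eps,a}$, and let $U_1,\dots,U_m$ be pairwise
disjoint unions of cells. Then some $\tb\in\ts_{\eps,a}$ coincides with $\tb_j$ on $U_j$ for
every $j$.
\item[(T3)] Let $a\le\frac14$. Let $\phi$ be continuous and affine on the cells, with
$|\nabla\phi|\le2$ and $|\phi|\ge8c_2a\eps$ at the vertices of $\rb_\eps$. Then
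$\{\phi\ge0\}$ is a union of simplices of some $\tb\in\ts_{\eps,a}$.
\end{itemize}
Only (T3) needs a proof. If $\phi$ changes sign on $F$, then $|\phi(x_F)|\le2c_2\eps$ and
$\phi(F)\supseteq[-8c_2a\eps,8c_2a\eps]$, so we can choose $z_F$ with $\phi(z_F)=0$. With
these choices $\phi$ does not change sign on any simplex of $\tb$.

From now on we fix sequences $\eps_n\to0$ and $a_n\in\,]0,\frac12]$, and write
$\ts_n:=\ts_{\eps_n,a_n}$. The {\it finite element space} $\as_n$ is the set of all
$w\in AD(0,\OB)$ which are affine on each simplex of some $\tb\in\ts_n$. Discrete deformations
will be sums of an element of $\as_n$ and of the boundary datum.

\head{The cost of a cut.}
A {\it discrete set} of order $n$ is a union $P\subseteq\OB$ of simplices of some
$\tb\in\ts_n$; we denote its inner normal by $\nu_P$. Let $(\Gamma_n)$ be a sequence of cracks
with $\sup_n\hn(\Gamma_n)<+\infty$. For a ball $A$ with rational center and radius, a
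half-space $H$, and $\lambda>0$, we set
\begin{equation}
\label{mn}
m_n(A,H,\lambda):=\inf\big\{\Es\big((\partial P\cap A)\setminus\Gamma_n\big)
+\lambda|(P\triangle H)\cap A|:P\text{ discrete set of order }n\big\}.
\end{equation}
We say that $(\Gamma_n)$ is {\it convergent} if $m:=\lim_nm_n$ exists for all
$(A,H,\lambda)$. The functions $m_n(A,\cdot,\cdot)$ are locally equibounded and
equicontinuous. Hence it suffices to check convergence on a fixed countable set of triples,
and every sequence has a convergent subsequence.

A point $x\in\partial\Om_B$ is {\it flat} if, in some ball centered at $x$ and disjoint from
$\partial_N\Om$, the set $\Om_B$ is a half-ball and $\Om$ is either the same half-ball or the
whole ball. A pair $(x,\nu)$ is {\it regular} if $x\in\Om_B$, or if $x$ is flat and $\nu$ is the
inner normal to $\Om_B$. Every crack $\Gamma$ can be oriented so that $(x,\nu_\Gamma(x))$ is
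regular $\hn$-a.e., and we always do so. The {\it residual toughness} of a convergent sequence
is defined on regular pairs by
\begin{equation}
\label{defh}
h(x,\nu):=\sup_{\Lambda>0}\ \limsup_{r\to0}\ \sup_{A\Subset B_r(x)}
\frac{m(A,H_{x,\nu},\Lambda/r)}{\omega_{N-1}r^{N-1}} .
\end{equation}
The inner supremum is lower semicontinuous in $(x,\nu)$ and increasing in $\Lambda$, so $h$ is a
Borel function. Passing to complements we see that $h$ is even in $\nu$ for $x\in\Om_B$. We
extend it evenly, and set $h:=k$ on the remaining pairs, which play no role. Notice that $h$
does not change along subsequences.

We say that $(\ts_n)$ has {\it effective toughness} $k_\infty$ if the sequence
$\Gamma_n=\emptyset$ is convergent with residual toughness $k_\infty$. This is always the case up
to a subsequence, and {\it we assume it from now on}. We write $\Es_\infty:=\Es_{k_\infty}$.
Clearly every residual toughness satisfies $h\le k_\infty$.

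\begin{proposition}
\label{kinfty}
Let $a:=\liminf_na_n$. Then $k\le k_\infty\le(1+Ca^2)k$, with $C$ depending only on
$N,c_1,c_2,K_1,K_2$. If $k(x,\cdot)$ is a multiple of the Euclidean norm for every $x$, then
$k_\infty\le(1+Ca^3)k$.
\end{proposition}

\begin{proof}
Let $(x,\nu)$ be regular and $H:=H_{x,\nu}$. Since $k$ is continuous, in computing
$k_\infty(x,\nu)$ we may replace $k$ by $k(x,\cdot)$. Choose $\xi\in\R^N$ such that
$\xi\cdot\nu=k(x,\nu)$ and $\xi\cdot\nu'\le k(x,\nu')$ for all $\nu'$. For
$\zeta\in C^1_c(B_2;[0,1])$ and $\zeta_r(y):=\zeta(\frac{y-x}r)$, the divergence theorem gives
\begin{equation}
\label{calib}
\int_{\partial P}\zeta_r\,\xi\cdot\nu_P\,d\hn
=k(x,\nu)\int_{\partial H}\zeta_r\,d\hn-\int(\chi_P-\chi_H)\,\xi\cdot\nabla\zeta_r\,dy .
\end{equation}
Take $\zeta$ supported in $B_1$, $A\supseteq\operatorname{supp}\zeta_r$, and
$\Lambda\ge K_2\|\nabla\zeta\|_\infty$. Then the last integral is absorbed by the volume term in
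\eqref{mn}. Letting $\zeta\uparrow\chi_{B_1}$ we get $k_\infty\ge k$.

If $x$ is flat, the choice $P=\OB$ shows that $k_\infty=k$. Let $x\in\Om_B$ and let $r$ be small.
The union of the cells of $\OB$ which meet $H$ gives $k_\infty\le C$. So we may assume that $a$ is
small and that $a_n\to a$. For $s\in\,]0,\eps_n[$ let $\phi$ be affine on the cells, with value
$(y-x)\cdot\nu-s$ at each vertex $y$, except that values of modulus less than $8c_2a_n\eps_n$ are
replaced by $8c_2a_n\eps_n$. Then $|\nabla\phi-\nu|\le Ca_n$. By (T3), $P:=\{\phi\ge0\}\cap\OB$ is a
discrete set, and $|(P\triangle H)\cap B_{2r}(x)|\to0$.

Averaging in $s$, we can choose $s$ so that at most $Ca_n(r/\eps_n)^{N-1}$ values are replaced in
$B_{3r}(x)$. Then on $\partial P\cap B_{2r}(x)$ we have $|\nu_P-\nu|\le Ca_n$, and $\nu_P=\nu$ outside
a set of measure $Ca_nr^{N-1}$. Now
$$
k(x,\nu_P)-\xi\cdot\nu_P\le2K_2|\nu_P-\nu|,
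$$
and in the Euclidean case the left-hand side is at most $\frac12K_2|\nu_P-\nu|^2$. The upper bounds
follow from \eqref{calib}, taking $\zeta=1$ on $B_1$ and letting $\zeta\downarrow\chi_{\overline B_1}$.
\end{proof}

\begin{remark}
\label{sharp}
The order $a^3$ is optimal; in particular, in general $k_\infty\ne k$ for fixed $a$. Let $N=2$,
$k(x,\nu)=|\nu|$ and $a_n=a$. Let $\rb_\eps$ be obtained by cutting the squares of $\eps\mathbb Z^2$
along a diagonal, and take the family of \cite{GP}. The union $\Sigma_n$ of the strips
$\{j\eps_n<x_2<(j+a)\eps_n\}$, $j\in\mathbb Z$, contains no vertex. So on every edge which meets
$\Sigma_n$ we have $t:=|\nu_P\cdot e_1|\ge a/2$. If $\nu\cdot e_1=a/4$, on these edges
$$
1-\nu\cdot\nu_P=\tfrac12|\nu_P-\nu|^2\ge t^2/8\ge at/16 .
$$
Hence the divergence-free field $\xi_n:=\nu+\frac a{16}\chi_{\Sigma_n}e_1$ satisfies
$\xi_n\cdot\nu_P\le1$ for every discrete set $P$. It converges weakly$^*$ to $\nu+\frac{a^2}{16}e_1$.
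Using $\xi_n$ in place of $\xi$ in the proof of the lower bound, we obtain
$k_\infty(x,\nu)\ge1+a^3/64$ in $\Om_B$.
\end{remark}

\begin{lemma}
\label{limitcrack}
Let $(\Gamma_n)$ be convergent, with residual toughness $h$. Among the cracks $\Gamma$ such that
$h(x,\nu_\Gamma)=0$ $\hn$-a.e.\ on $\Gamma$ there is a largest one with respect to $\tsub$, which we
call the {\rm limit crack} of $(\Gamma_n)$. For this crack, every weak$^*$ cluster point $\mu$ of the
measures $k(x,\nu_{\Gamma_n})\hn\res\Gamma_n$ satisfies
\begin{equation}
\label{lsc}
\mu\ge k_\infty(x,\nu_\Gamma)\,\hn\res\Gamma .
\end{equation}
In particular $\Es_\infty(\Gamma)\le\liminf_n\Es(\Gamma_n)$.
\end{lemma}

\begin{proof}
Since $\Es(\partial P\cap A)\le\Es((\partial P\cap A)\setminus\Gamma_n)+\Es(\Gamma_n\cap A)$, for every
regular pair we have
$$
k_\infty(x,\nu)\le h(x,\nu)+\limsup_{r\to0}\frac{\mu(B_r(x))}{\omega_{N-1}r^{N-1}} .
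$$
By the Besicovitch differentiation theorem, \eqref{lsc} holds for every crack on which $h$ vanishes.
As $k_\infty\ge K_1$, these cracks have uniformly bounded measure. Their family is therefore closed
under countable unions, and an element of maximal measure is the largest.
\end{proof}

\section{The transfer of jump}
\label{sectransfer}

We first show that the jumps of limits of finite element functions lie in the limit crack. The main
step is the following lemma, in which nothing is assumed on the shape of the simplices of $\tb$.

\begin{lemma}
\label{separation}
For all $M,\eta>0$ there exist $L,\eps_0>0$ with the following property. Let $\rb$ be a regular
triangulation of size $\eps\le\eps_0$ covering $B_2$, and let $\tb$ be a triangulation which divides
each cell of $\rb$ into at most $(N+1)!$ simplices. Let $w$ be affine on each simplex of $\tb$, with
$$
\hn(S(w)\cap B_2)\le M,\qquad\|e(w)\|_{L^p(B_2)}\le1,
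$$
and set $f:=\min\{1,L^{-1}\log(1+|w|)\}$. Then there exists $z:B_1\to[0,1]$, constant on each simplex
of $\tb$, such that
$$
\int_{B_1}|z-f|\,dx+|Dz|(B_1\setminus S(w))\le\eta .
$$
\end{lemma}

\begin{proof}
Constants may depend on $M$, and $L\ge1$. We consider only the cells which meet $\overline B_1$; for
small $\eps_0$ they lie in $B_2$. The function $f$ is piecewise Lipschitz with $S(f)\tsub S(w)$, and by
Theorem \ref{korn}
\begin{equation}
\label{gradf}
\int_{B_2}|\nabla f|\,dx\le C/L,\qquad|Df|(B_2)\le C .
\end{equation}
We approximate $f$ in two ways, one suited to the neighborhood of the crack and the other to its
complement.

\step{Step 1. Maxima on the simplices.}
On $T\in\tb$ set $\bar f:=\bar f_T:=\sup_{\mathring T}f$. If $\varphi$ is a scalar affine function with
$\max_T|\varphi|=1$, then $\int_T|\log|\varphi||\,dx\le C|T|$, by affine invariance. Applying this to the
component of $w$ in the direction of its largest value, we get
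\begin{equation}
\label{barf}
\int_T|\bar f-f|\,dx\le C|T|/L .
\end{equation}
Let $\theta>0$, and let $F$ be a face of $T$ with $\hn(F)\ge\theta\eps^{N-1}$. Then $F$ contains an
$(N-1)$-ball of radius $c\theta\eps$, so the derivatives of $w|_T$ tangential to $F$ are bounded by
$C_\theta\eps^{-1}\max_F|w|$. The normal derivative is controlled by the tangential ones and by $e(w)$.
The height of $T$ over $F$ is $N|T|/\hn(F)\le c_2\eps$. Hence
$$
\max_T|w|\le C_\theta\Big(\max_F|w|+\eps^{1-N}\int_T|e(w)|\,dx\Big),
$$
where all values are those of $w|_T$. If $F=T\cap T'$ is not part of $S(w)$, then $\max_F|w|$ is the same
from both sides. Taking logarithms, we deduce that
\begin{equation}
\label{face}
\hn(F)\,|\bar f_T-\bar f_{T'}|\le\theta\eps^{N-1}
+\frac{C_\theta}L\Big(\eps^{N-1}+\int_{T\cup T'}|e(w)|\,dx\Big).
\end{equation}
This is trivially true also when $\hn(F)<\theta\eps^{N-1}$.

\step{Step 2. Medians on the cells.}
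On each cell $R$ let $\hat f:=\hat f_R$ be a median of $f$. By Poincar\'e's inequality
\begin{equation}
\label{hatf}
\int_R|f-\hat f|\,dx\le C\eps|Df|(\mathring R).
\end{equation}
Let $R,R'$ be cells with a common face. For $s$ strictly between $\hat f_R$ and $\hat f_{R'}$, the set
$\{f>s\}$ fills at least half of one cell and at most half of the other. By the relative isoperimetric
inequality, its perimeter in the interior of $R\cup R'$ is at least $3c_0\eps^{N-1}$, with
$c_0=c_0(N,c_1,c_2)>0$. We call a cell $R$ {\it cracked} if $\hn(S(w)\cap R)\ge c_0\eps^{N-1}$. If neither
$R$ nor $R'$ is cracked, the coarea formula gives
\begin{equation}
\label{median}
c_0\eps^{N-1}|\hat f_R-\hat f_{R'}|\le\int_{R\cup R'}|\nabla f|\,dx .
\end{equation}

\step{Step 3. Interpolation.}
Let $K\ge1$, let $d_R$ be the distance of $R$ from the union of the cracked cells ($+\infty$ if there are
none), and set
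$$
\phi_R:=\Big(1-\frac{d_R}{K\eps}\Big)^+,\qquad z:=\phi_R\bar f+(1-\phi_R)\hat f\quad\text{on }R .
$$
By \eqref{gradf}, \eqref{barf} and \eqref{hatf} we have $\int_{B_1}|z-f|\,dx\le C(L^{-1}+\eps)$.

Call $R$ {\it near} if $d_R\le(K+c_2)\eps$. There are at most $C\eps^{1-N}$ cracked cells, hence at most
$CK^N\eps^{1-N}$ near cells. By \eqref{face}, the sum $\Sigma$ of $\hn(F)|\bar f_T-\bar f_{T'}|$ over the
faces $F=T\cap T'$ which lie in near cells and are not part of $S(w)$ satisfies
$$
\Sigma\le CK^N(\theta+C_\theta/L).
$$
For adjacent simplices $T\subseteq R$ and $T'\subseteq R'$, where possibly $R=R'$, we write
$$
z_T-z_{T'}=\phi_{R'}(\bar f_T-\bar f_{T'})+(1-\phi_{R'})(\hat f_R-\hat f_{R'})
+(\phi_R-\phi_{R'})(\bar f_T-\hat f_R).
$$
The first term contributes at most $\Sigma$ to $|Dz|(B_1\setminus S(w))$. The second vanishes if $R$ or
$R'$ is cracked, so it contributes at most $C/L$ by \eqref{median} and \eqref{gradf}. The third lives on the
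boundaries of near cells, and $|\phi_R-\phi_{R'}|\le c_2/K$. By the trace inequality in $BV(\mathring R)$,
\eqref{barf} and \eqref{hatf},
$$
\sum_{R\text{ near}}\int_{\partial R}|\bar f-\hat f_R|\,d\hn
\le C\sum_{R\text{ near}}\Big(\frac{\eps^{N-1}}L+|Df|(\mathring R)+|D\bar f|(\mathring R)\Big)
\le C\Big(\frac{K^N}L+1+\Sigma\Big).
$$
Altogether $|Dz|(B_1\setminus S(w))\le C/K+CK^N(\theta+C_\theta/L)$. We conclude by choosing $K$, $\theta$,
$L$ and $\eps_0$ in this order.
\end{proof}

\begin{proposition}
\label{inclusion}
Let $(\Gamma_n)$ be convergent, with limit crack $\Gamma$. Let $w_n\in\as_n$ be such that
$S^0(w_n)\tsub\Gamma_n$ and, along a subsequence, $w_n\weak w$ weakly in $X$ with escape set $Z$. Then
$$
S:=S^0(w)\cup(\partial^*Z\setminus\partial_N\Om)\tsub\Gamma .
$$
\end{proposition}

\begin{proof}
Extend all functions by zero outside $\Om$. The lower semicontinuity in Theorem \ref{compact}, applied in
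balls disjoint from $\OB\cup\partial_N\Om$, shows that $S$ is a crack. We must prove that the residual
toughness $h$ vanishes on $S$.

Up to a subsequence, the measures $\hn\res S^0(w_n)+|e(w_n)|^p\,dx$ converge weakly$^*$ to a finite measure
$\mu$. For $\hn$-a.e.\ $x\in S$ the following facts hold, with $\nu:=\nu_S(x)$ and $H:=H_{x,\nu}$. The pair
$(x,\nu)$ is regular. There is $M$ such that $\mu(\overline B_{2r}(x))<Mr^{N-1}$ for small $r$
\cite[Theorem 2.56]{AFP}. On one side of $\partial H$ the set $Z$ has density zero and $w$ has an approximate
limit $b$. On the other side either $Z$ has density zero and $w$ has an approximate limit $b'\ne b$, or $Z$
has full density, in which case we put $b':=\infty$.

Fix such an $x$ and $\eta>0$. Let $L$ be given by Lemma \ref{separation}, and choose $\lambda>0$ with
$|b'-b|>\lambda e^L$. Set
$$
\tilde w_n(y):=\lambda^{-1}\big(w_n(x+ry)-b\big),\qquad y\in B_2 .
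$$
For small $r$ and then large $n$ we have $\hn(S(\tilde w_n))\le M$ and
$\|e(\tilde w_n)\|_p^p\le\lambda^{-p}Mr^{p-1}\le1$. So Lemma \ref{separation} applies to $\tilde w_n$; if
$x\in\partial\Om$, we first extend the triangulations near $x$ by reflection across $\partial H$. As
$n\to\infty$ and then $r\to0$, the corresponding functions $f$ converge in $L^1(B_1)$ to $0$ on the side of
$b$ and to $1$ on the side of $b'$.

We apply the coarea formula to $z$, or to $1-z$, between the levels $\frac13$ and $\frac23$, and scale back.
For small $r$ and large $n$ we obtain a union $P$ of simplices such that
\begin{equation}
\label{cheap}
\hn\big((\partial P\cap B_r(x))\setminus S^0(w_n)\big)+r^{-1}|(P\triangle H)\cap B_r(x)|\le C\eta r^{N-1},
\end{equation}
with $C=C(N)$. If $x$ is flat, we remove from $P$ the simplices which are not in $\OB$. The new boundary
created in $B_r(x)$ is measured by the trace of $\chi_P$ on $\partial H$ from the half-ball
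$B_r(x)\setminus\overline H$. This half-ball does not meet $S^0(w_n)$, so by the trace inequality
\eqref{cheap} remains true with a larger $C(N)$. Thus $P$ is a discrete set, and the $\limsup$ in
\eqref{defh} is at most $C(K_2+\Lambda)\eta$. Since $\eta$ is arbitrary, $h(x,\nu)=0$.
\end{proof}

Next we define an interpolation on the fixed triangulation, which loses a constant factor in the surface
energy. It will be used only where the crack is small.

\begin{lemma}
\label{interp}
With every $v\in X$ one can associate functions $I_nv$, affine on the cells of $\rb_{\eps_n}$, in such a way
that the following facts hold.
\begin{itemize}
\item[(a)] $I_nv\to v$ strongly in $X$, and $I_n0=0$.
\item[(b)] $\hn(S(I_nv)\cap E)\le C\hn(S(v)\cap E')$ for every Borel set $E$, where $E'$ is the closed
$c_2\eps_n$-neighborhood of $E$. The same holds with $S^0$ in place of $S$. If $S^0(v)\tsub\OB$, then
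$S^0(I_nv)\tsub\OB$.
\item[(c)] On a cell $R$, $I_nv$ depends only on the values of $v$ on the cells which meet $R$. If these cells
lie in a ball $B\subseteq\Om$ in which $\Om_B$ is a half-ball, $R\not\subseteq\OB$, and $v$ has no jumps in
$B\setminus\OB$, then $I_nv$ on $R$ depends only on $v|_{B\setminus\OB}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\eps=\eps_n$. Extend $v$ by zero, and let $J$ be the jump set of the extension. For a cell $R$, with
$R^*$ its $3c_2\eps$-neighborhood, set
$$
o_R^p:=\eps^{-2N}\int_{R^*}\int_{R^*}|\D v(x)-\D v(y)|^p\,dx\,dy .
$$
By the continuity of translations in $L^p$, $\sum_R\eps^No_R^p\to0$.

Fix a small $c>0$. If $\hn(J\cap\mathring R)>c\eps^{N-1}$, we call $R$ {\it broken} and set $l_R:=0$.
Otherwise, let $\xi_R$ be the mean of $\D v$ on $R$, and apply Theorem \ref{ccs} to $v-\xi_Rx$ in
$\mathring R$. Let $\omega_R$ be the exceptional set, and let $l_R$ be a best affine approximation of $v$ in
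$L^1(R\setminus\omega_R)$. These choices are made depending only on $v|_R$. By Theorem \ref{ccs} and
\eqref{poly},
\begin{equation}
\label{lR}
|\D l_R-\xi_R|+\eps^{-N-1}\int_{R\setminus\omega_R}|v-l_R|\,dx
\le C\eps^{-N/p}\|\D v-\xi_R\|_{L^p(R)},\qquad
\sup_R|l_R|\le C\eps^{-N}\int_R|v|\,dx .
\end{equation}
The broken cells and the sets $\omega_R$ have total volume at most $C\eps\hn(J)$.

For a face $F$ of $\rb_\eps$, let $D_F$ be the union of the relative interior of $F$ and of the interiors of the
one or two cells containing $F$. We call $F$ {\it intact} if $\hn(J\cap D_F)\le c\eps^{N-1}$. We regard the
exterior of $\Om$ as one more cell, with affine function $0$. Since $\Om$ is Lipschitz, a ball centered at $x_F$
with radius comparable to $\eps$ is divided by $F$ into two halves, contained in the two adjacent cells $R$
and $R'$. If $F$ is intact, we apply Theorem \ref{ccs} to $v-\xi_Rx$ in this ball. For small $c$ the
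exceptional sets fill less than half of each half-ball. By \eqref{lR} and \eqref{poly} we obtain
\begin{equation}
\label{lRR}
\sup_{R''}|l_R-l_{R'}|\le C\eps\,o_{R''}\qquad\text{for every cell $R''$ of $\rb_\eps$ which meets }F .
\end{equation}

Order the cells once and for all: first the exterior, then the cells not contained in $\OB$, then the others.
At each vertex $y$, divide the cells containing $y$ into classes, two cells being in the same class if they are
connected by a chain of intact faces containing $y$. On a cell $R$, let $I_nv$ be the affine function whose value
at each vertex $y$ is $l_{R'}(y)$, where $R'$ is the first cell in the class of $R$ at $y$.

The function $I_nv$ is continuous across intact faces and vanishes on intact boundary faces. Every other face
satisfies $\hn(F)\le C\hn(J\cap D_F)$. If $S^0(v)\tsub\OB$, all faces not contained in $\OB\cup\partial_N\Om$ are
intact. This proves (b).

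The first part of (c) is clear. In the second part, the cells outside $\Om_B$ around a vertex of $R$ are connected
through intact faces. They thus lie in one class, whose first element is the first of them.

Finally, $I_nv=0$ on broken cells, and $\sup_R|I_nv-l_R|\le C\eps o_R$ on the others by \eqref{lRR}. Together with
\eqref{lR}, this gives $I_nv\to v$ in measure and $\D I_nv\to\D v$ in $L^p$. In case (F), by \eqref{lR},
$|I_nv|$ is bounded by a multiple of the maximal function of $v$, which belongs to $L^q$. Hence $I_nv\to v$ in
$L^q$, and (a) is proved.
\end{proof}

We can now prove the transfer of jump. The covering argument comes from \cite{FL}, and the use of Nitsche's
reflection \cite{Ni} in this context from \cite{FS}.

\begin{proposition}
\label{transfer}
Let $(\Gamma_n)$ be convergent, with limit crack $\Gamma$. For every $v\in AD(0,\OB)$ there exist $v_n\in\as_n$
such that $v_n\to v$ strongly in $X$ and
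$$
\limsup_n\Es\big(S^0(v_n)\setminus\Gamma_n\big)\le\Es_\infty\big(S^0(v)\setminus\Gamma\big).
$$
\end{proposition}

\begin{proof}
Let $S:=S^0(v)$, extend $v$ by zero, and let $h$ be the residual toughness. Since $h\le k_\infty$ and $h=0$ on
$\Gamma$, it suffices to bound the $\limsup$ by $\Es_h(S)$. Fix a small $\sigma>0$. Constants will not depend on
$\sigma$ or $n$.

\step{Step 1. Covering.}
At $\hn$-a.e.\ point, $S$ has an approximate tangent plane and $h(x,\nu_S)$ has a Lebesgue point. By \eqref{defh}
and the Vitali--Besicovitch theorem we find finitely many balls $B^j=B_{r_j}(x_j)$, with $x_j\in S$, $r_j\le\sigma$
and disjoint closures, which have the following properties. Each $B^j$ is contained in $\Om_B$, or is as in the
definition of a flat point. Setting $\nu_j:=\nu_S(x_j)$, $H_j:=H_{x_j,\nu_j}$ and
$d_j(y):=(y-x_j)\cdot\nu_j$, we have $\sum_jr_j^{N-1}\le C$ and
\begin{equation}
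\label{cover}
\hn\Big(S\setminus\bigcup_jB_{(1-5\sigma)r_j}(x_j)\Big)
+\sum_j\hn\big(S\cap B^j\cap\{|d_j|>\sigma r_j\}\big)\le C\sigma .
\end{equation}
Moreover, taking $\Lambda=\sigma^{-2}$ in \eqref{defh}, for large $n$ there are discrete sets $P_j=P_{j,n}$ such
that, with $A_j:=B_{(1-\sigma)r_j}(x_j)$,
\begin{equation}
\label{Pj}
\Es\big((\partial P_j\cap A_j)\setminus\Gamma_n\big)+\frac{|(P_j\triangle H_j)\cap A_j|}{\sigma^2r_j}
\le\Es_h(S\cap B^j)+\sigma r_j^{N-1}\le Cr_j^{N-1}.
\end{equation}

\step{Step 2. Reflections.}
Let $M_1:=I-2\nu_j\otimes\nu_j$ and $M_2:=I-\frac32\nu_j\otimes\nu_j$. A function given on one side of a plane
through $y_0$ normal to $\nu_j$ can be extended to the other side by
$$
-3M_1v\big(y_0+M_1(y-y_0)\big)+4M_2v\big(y_0+M_2(y-y_0)\big).
$$
Since $-3M_1+4M_2=I$, no jump is created on the plane. The operator $\D$ applied to the extension is the same
combination of the matrices $M_i\,\D v\,M_i$.

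In $A_j':=B_{(1-2\sigma)r_j}(x_j)$, let $v_j^+$ be the extension of $v$ from $\{d_j>\sigma r_j\}$. Let $v_j^-$ be the
extension of $v$ from $\{d_j<-\sigma r_j\}$ if $x_j\in\Om_B$, and from $\{d_j<0\}$ if $x_j$ is flat. In particular
$v_j^-=0$ if $x_j\in\partial\Om$. Only values of $v$ in $B^j$ are used. Setting $v_j^\pm:=0$ outside $A_j'$ and
restricting to $\Om$, we obtain elements of $X$ such that, by \eqref{cover},
\begin{equation}
\label{vpm}
\sum_j\hn(S(v_j^\pm)\cap A_j')\le C\sigma,\qquad\|\D v_j^\pm\|_p\le C\|\D v\|_{L^p(B^j)} .
\end{equation}
In case (F) we also have $\|v_j^\pm\|_q\le C\|v\|_{L^q(B^j)}$.

\step{Step 3. Construction of $v_n$.}
Let $U_j$ be the union of the cells which meet $B_{\rho}(x_j)$, where
$\rho=\rho_{j,n}\in\,](1-4\sigma)r_j,(1-3\sigma)r_j[$ will be chosen below. Set
$$
v_n:=I_nv_j^+\ \text{ on }U_j\cap P_j,\qquad v_n:=I_nv_j^-\ \text{ on }U_j\setminus P_j,\qquad
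v_n:=I_nv\ \text{ outside }\bigcup_jU_j .
$$
Let $n$ be large. By (T2), $v_n$ is affine on the simplices of a triangulation in $\ts_n$. Since $P_j\subseteq\OB$,
Lemma \ref{interp}(c) gives $v_n=I_nv$ on all cells outside $\Om_B$. Hence $v_n\in\as_n$.

Inside $U_j$ the jumps of $v_n$ lie in $\partial P_j\cup S(I_nv_j^+)\cup S(I_nv_j^-)$. On $U_j\cap\partial\Om$ we have
$v_n=0$ outside $\partial P_j$. The remaining part of $S^0(v_n)$ is contained in
$S^0(I_nv)\setminus\bigcup_jB_{(1-4\sigma)r_j}(x_j)$, except for the sets $\Xi_j\subseteq\partial U_j\cap\Om$ where
the inner traces of $v_n$ and $I_nv$ differ. By Lemma \ref{interp}(b) and \eqref{cover}--\eqref{vpm},
\begin{equation}
\label{almost}
\Es\big(S^0(v_n)\setminus\Gamma_n\big)\le\Es_h(S)+C\sigma+K_2\sum_j\hn(\Xi_j).
\end{equation}

The cells $R\subseteq U_j$ with a face in $\partial U_j\cap\Om$ lie within distance $2c_2\eps_n$ of
$\partial B_\rho(x_j)$. Those which meet $\{|d_j|\le2\sigma r_j\}$ have total boundary at most $C\sigma r_j^{N-1}$. On
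each of the others $\chi_{H_j}$ is constant, and by Lemma \ref{interp}(c) we have $v_n=I_nv$ wherever
$\chi_{P_j}=\chi_{H_j}$. By the trace inequality, such a cell contributes to $\hn(\Xi_j)$ at most
$$
C\big(\eps_n^{-1}|(P_j\triangle H_j)\cap R|+\hn(\partial P_j\cap\mathring R)\big).
$$
A given cell is involved only for $\rho$ in an interval of length $C\eps_n$. Averaging, we can choose $\rho$ so that
$$
\hn(\Xi_j)\le C\sigma r_j^{N-1}+\frac C{\sigma r_j}\Big(|(P_j\triangle H_j)\cap A_j|
+\eps_n\hn(\partial P_j\cap A_j)\Big).
$$
By \eqref{Pj} and the bound on $\hn(\Gamma_n)$, the right-hand side is at most $C\sigma r_j^{N-1}$ for large $n$. So the
right-hand side of \eqref{almost} is at most $\Es_h(S)+C\sigma$.

Finally, $E:=\bigcup_jB^j$ has volume at most $C\sigma$, and $v_n\to v$ in measure outside $E$. By Lemma
\ref{interp}(a) and \eqref{vpm}, $\limsup_n\|\D v_n-\D v\|_p\le C\|\D v\|_{L^p(E)}$, and likewise for the $L^q$ norms
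in case (F). We conclude by letting $\sigma=\sigma_n$ tend to zero slowly enough.
\end{proof}

\section{Preexisting cracks and the discrete evolution}
\label{discrete}

As in \cite{GP}, the preexisting crack has the form $\Gamma^0=S^0(z)$ with $z\in AD(0,\OB)$. We say that
$(\Gamma^0_n)$ {\it approximates} $\Gamma^0$ if
\begin{equation}
\label{initial}
\Gamma_n^0=S^0(z_n),\quad z_n\in\as_n,\qquad z_n\weak z\ \text{ weakly in }X,\qquad
\Es(\Gamma^0_n)\to\Es_\infty(\Gamma^0).
\end{equation}
For $a_n\to0$ this includes the approximations constructed in \cite[Proposition 5.1]{GP}.

\begin{proposition}
Every preexisting crack admits an approximation.
\end{proposition}

\begin{proof}
Proposition \ref{transfer} with $\Gamma_n=\emptyset$ gives $z_n\to z$ strongly in $X$ with
$\limsup_n\Es(S^0(z_n))\le\Es_\infty(\Gamma^0)$. The opposite inequality for the $\liminf$ follows from Proposition
\ref{inclusion} and Lemma \ref{limitcrack}, applied to convergent subsequences of $(S^0(z_n))$.
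\end{proof}

Let $g_n\to g$ in $W^{1,1}([0,T];V)$, with $g_n(t)$ continuous and affine on the cells of $\rb_{\eps_n}$. Let
$0=t_n^0<t_n^1<\dots<t_n^{i_n}=T$ be subdivisions with steps at most $\delta_n\to0$. Starting from
$\Gamma_{n,-1}:=\Gamma_n^0$, let $w_{n,i}$ be any solution of
\begin{equation}
\label{incremental}
\min_{w\in\as_n}\Big\{\Eb(t_n^i)\big(g_n(t_n^i)+w\big)+\Es\big(S^0(w)\setminus\Gamma_{n,i-1}\big)\Big\},
\end{equation}
and set $\Gamma_{n,i}:=\Gamma_{n,i-1}\cup S^0(w_{n,i})$.

\begin{proposition}
Problem \eqref{incremental} has a solution.
\end{proposition}

\begin{proof}
The triangulations in $\ts_n$ have the same combinatorial structure, depend on a compact set of parameters, and are
uniformly nondegenerate since $a_n>0$. Along a minimizing sequence we may thus assume that they converge, and that the
list of faces forming $S^0(w)$ is fixed.

In case (F) the coefficients of the affine pieces are bounded by (E3). In case (L), group the simplices which are
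connected through unlisted faces. On each group with no unlisted face in $\partial_D\Om$, subtract a rigid motion so that
the coefficients are bounded on one simplex. This changes neither $e(w)$ nor the continuity across unlisted faces. An
affine map is controlled by its symmetric gradient and by its values on a face, so now all coefficients are bounded.

A limit of the coefficients defines a function $w\in\as_n$ such that $S^0(w)$ lies in the limits of the listed faces.
The elastic energies converge. Since $\Gamma_{n,i-1}$ is closed up to a negligible set, the surface energy of the part of
the listed faces outside $\Gamma_{n,i-1}$ is lower semicontinuous. Hence $w$ is a minimizer.
\end{proof}

For $t\in[0,T]$, let $i$ be the largest index with $t_n^i\le t$. The {\it discrete evolution} is defined by
$$
\tau_n(t):=t_n^i,\qquad w_n(t):=w_{n,i},\qquad u_n(t):=g_n(t_n^i)+w_{n,i},\qquad\Gamma_n(t):=\Gamma_{n,i}.
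$$
We also set $\hat u_n(t):=g_n(t)+w_n(t)$ and
$$
E_n(t):=\Eb(\tau_n(t))(u_n(t))+\Es(\Gamma_n(t)),\qquad
\vartheta_n(t):=\langle\partial\Eb(t)(\hat u_n(t)),\dot g_n(t)\rangle+\dEb(t)(\hat u_n(t)).
$$

\begin{proposition}
\label{estimates}
For all $t\in[0,T]$ and $w\in\as_n$ we have
\begin{gather}
\label{dmin}
\Eb(\tau_n(t))(u_n(t))\le\Eb(\tau_n(t))\big(g_n(\tau_n(t))+w\big)+\Es\big(S^0(w)\setminus\Gamma_n(t)\big),\\
\label{denergy}
E_n(t)\le E_n(0)+\int_0^{\tau_n(t)}\vartheta_n(s)\,ds .
\end{gather}
Moreover $\|u_n(t)\|_Y+\hn(\Gamma_n(t))\le C$ and $|\vartheta_n|\le C\|\dot g_n\|_V+\psi$, with $\psi\in L^1(0,T)$.
\end{proposition}

\begin{proof}
Inequality \eqref{dmin} follows from \eqref{incremental}, because
$\Es(S^0(w)\setminus\Gamma_{n,i-1})\le\Es(S^0(w)\setminus\Gamma_{n,i})+\Es(\Gamma_{n,i}\setminus\Gamma_{n,i-1})$.
Testing \eqref{incremental} with $w_{n,i-1}$ and using Lemma \ref{power}(a) for $g_n$, we get
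$E_n(t_n^i)\le E_n(t_n^{i-1})+\int_{t_n^{i-1}}^{t_n^i}\vartheta_n\,ds$, whence \eqref{denergy}. The choice $w=0$ in
\eqref{dmin} and (E3) give the bound on $u_n(t)$, and the bound on $\vartheta_n$ follows from (E1) and (E2). Since
$E_n(0)\le\Eb(0)(g_n(0))+\Es(\Gamma_n^0)$, \eqref{denergy} bounds $\hn(\Gamma_n(t))$.
\end{proof}

\section{The convergence result}
\label{approx}

The main result of the paper is the following.

\begin{theorem}
\label{mainthm}
Let $N\ge2$, and consider either model {\rm(F)} or model {\rm(L)}. Let $\delta_n\to0$, $\eps_n\to0$ and
$a_n\in\,]0,\frac12]$ be arbitrary sequences. Up to a subsequence, the triangulations have an effective toughness
$k_\infty$, and
$$
k\le k_\infty\le\big(1+C\liminf_na_n^2\big)\,k ;
$$
in particular $k_\infty=k$ whenever $a_n\to0$.

Let $(\Gamma_n^0)$ approximate the preexisting crack $\Gamma^0$, let $g_n\to g$ be as in Section \ref{discrete}, and let
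$(u_n,\Gamma_n)$ be any corresponding discrete evolutions. Then there exist a further subsequence, independent of $t$, and
a quasistatic evolution $t\mapsto(u(t),\Gamma(t))$ with toughness $k_\infty$, boundary datum $g$ and preexisting crack
$\Gamma^0$, such that for every $t\in[0,T]$ the following facts hold.
\begin{itemize}
\item[(a)] The sequence $(u_n(t))$ is weakly precompact in $X$, and $u(t)$ is one of its accumulation points. Every
accumulation point $\tilde u$ belongs to $AD(g(t),\Gamma(t))$ and satisfies
\begin{equation}
\label{minimality}
\Eb(t)(\tilde u)\le\Eb(t)(v)+\Es_\infty\big(S^{g(t)}(v)\setminus\Gamma(t)\big)
\qquad\text{for all }v\in AD(g(t),\OB).
\end{equation}
\item[(b)] We have $\Eb(t)(u_n(t))\to\Eb(t)(u(t))$ and $\Es(\Gamma_n(t))\to\Es_\infty(\Gamma(t))$. More precisely,
$$
k(x,\nu_{\Gamma_n(t)})\,\hn\res\Gamma_n(t)\ \overset{*}{\weak}\ k_\infty(x,\nu_{\Gamma(t)})\,\hn\res\Gamma(t)
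\qquad\text{as measures on }\overline\Om .
$$
\end{itemize}
\end{theorem}

\begin{proof}
The assertions on $k_\infty$ were proved in Section \ref{fem}. Passing to a subsequence, we may assume that
$\dot g_n(t)\to\dot g(t)$ in $V$ for a.e.\ $t$, and that the functions $|\vartheta_n|$ have an integrable majorant. For every
$t$ we have $g_n(\tau_n(t))\to g(t)$ and $\hat u_n(t)-u_n(t)\to0$ in $V$. By (E1), (E2) and Proposition \ref{estimates}, in the
limits of elastic energies we may therefore exchange $\tau_n(t)$ with $t$, and $u_n(t)$ with $\hat u_n(t)$.

\step{Step 1. The cracks.}
The quantities \eqref{mn} relative to $\Gamma_n(t)$ are nonincreasing in $t$. We apply Helly's theorem to countably many
triples $(A,H,\lambda)$, and obtain a subsequence along which $(\Gamma_n^0)$ is convergent and $(\Gamma_n(t))$ is convergent for
{\it every} $t$. Let $\Gamma(t)$ be the limit crack of $(\Gamma_n(t))$. The residual toughness is nonincreasing in $t$, so
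$\Gamma(s)\tsub\Gamma(t)$ for $s\le t$. By Proposition \ref{inclusion} applied to $z_n$, the crack $\Gamma^0$ is contained in the
limit crack of $(\Gamma_n^0)$, and in $\Gamma(0)$. This proves irreversibility. By Lemma \ref{limitcrack},
\begin{equation}
\label{lsct}
\Es_\infty(\Gamma(t))\le\liminf_n\Es(\Gamma_n(t)).
\end{equation}

\step{Step 2. Static equilibrium.}
Precompactness follows from Proposition \ref{estimates} and Theorem \ref{compact}. Let $u_n(t)\weak\tilde u$ along a subsequence,
with escape set $Z$. Then $w_n(t)\weak w:=(\tilde u-g(t))\chi_{\Om\setminus Z}$, and $\tilde u-g(t)=w-g(t)\chi_Z$. By Proposition
\ref{inclusion},
$$
S^{g(t)}(\tilde u)\tsub S^0(w)\cup(\partial^*Z\setminus\partial_N\Om)\tsub\Gamma(t).
$$
Given $v\in AD(g(t),\OB)$, we apply Proposition \ref{transfer} to $v-g(t)$ and use the resulting functions in \eqref{dmin}. They
converge in $Y$; in case (F) the traces converge because there are no jumps in $\Om_S$. With (E3) we obtain
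$$
\Eb(t)(\tilde u)\le\limsup_n\Eb(t)(u_n(t))\le\Eb(t)(v)+\Es_\infty\big(S^{g(t)}(v)\setminus\Gamma(t)\big),
$$
where the $\limsup$ is taken along the whole sequence. This proves \eqref{minimality}, which implies static equilibrium for
$(\tilde u,\Gamma(t))$. The choice $v=\tilde u$ shows that every accumulation point has energy $\limsup_n\Eb(t)(u_n(t))$. Applying
this and (E3) to a subsequence realizing the $\liminf$, we get
\begin{equation}
\label{bulk}
\lim_n\Eb(t)(u_n(t))=\Eb(t)(\tilde u)\qquad\text{for every accumulation point }\tilde u .
\end{equation}

\step{Step 3. The deformations and the initial condition.}
Following \cite{DMFT}, set $\vartheta:=\limsup_n\vartheta_n\in L^1(0,T)$. For a.e.\ $t$ we choose a subsequence along which
$\vartheta_n(t)\to\vartheta(t)$ and $u_n(t)$ converges weakly, and we call $u(t)$ the limit. For the remaining $t$, let $u(t)$ be any
accumulation point. By \eqref{bulk}, Lemma \ref{power}(b) and (E3),
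$$
\vartheta(t)=\mathcal P(t,u(t))\qquad\text{for a.e.\ }t .
$$
Let $E(t):=\Eb(t)(u(t))+\Es_\infty(\Gamma(t))$. By \eqref{lsct} and \eqref{bulk} we have $E(t)\le\liminf_nE_n(t)$.

Let $v\in AD(g(0),\OB)$. We test \eqref{incremental} for $i=0$ with the functions given by Proposition \ref{transfer} for
$(\Gamma_n^0)$ and $v-g(0)$. By \eqref{initial},
$$
E(0)\le\limsup_nE_n(0)\le\Eb(0)(v)+\Es_\infty\big(\Gamma^0\cup S^{g(0)}(v)\big).
$$
This gives condition (1) of Definition \ref{defqse}. For $v=u(0)$ the right-hand side is at most $E(0)$, so $E_n(0)\to E(0)$.

\step{Step 4. Nondissipativity.}
By \eqref{denergy} and Fatou's lemma,
\begin{equation}
\label{upper}
E(t)\le\liminf_nE_n(t)\le\limsup_nE_n(t)\le E(0)+\int_0^t\vartheta(s)\,ds .
\end{equation}
For $s<t$, we test static equilibrium at time $s$ with the pair $(u(t)-g(t)+g(s),\Gamma(t))$, and find
\begin{equation}
\label{lower}
E(t)-E(s)\ge\Eb(t)(u(t))-\Eb(s)\big(u(t)-g(t)+g(s)\big).
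\end{equation}
Since $u(t)$ is bounded in $Y$, the right-hand side is at least $-\int_s^t\psi$ for a fixed $\psi\in L^1(0,T)$. Hence
$E(t)+\int_0^t\psi$ is nondecreasing. It follows that $E$ is differentiable a.e.\ and that $E(t)-E(0)\ge\int_0^t\dot E$. Dividing
\eqref{lower} by $t-s$ and letting $s\uparrow t$, by Lemma \ref{power}(a) we get $\dot E(t)\ge\mathcal P(t,u(t))=\vartheta(t)$ for
a.e.\ $t$. So all the inequalities in \eqref{upper} are equalities, and $(u,\Gamma)$ is a quasistatic evolution.

In particular $E_n(t)\to E(t)$, and by \eqref{bulk} the surface energies converge. The two measures in \eqref{lsc} then have the same
mass, so they coincide. This proves (b).
\end{proof}

\begin{remark}
Every $g\in W^{1,1}([0,T];V)$ admits approximations $g_n$, by density of smooth functions and nodal interpolation. Taking $a_n\to0$ in
model (L), we obtain the existence of a quasistatic evolution for the Griffith energy
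$$
\int_\Om\mathbb Ce(u):e(u)\,dx+\hn(\Gamma),
$$
with $\mathbb C$ positive definite on symmetric matrices, in every polyhedral Lipschitz domain of $\R^N$. No bound on the displacements
and no restriction on the topology of the cracks is required. For $N=2$ this is due to \cite{FS}.
\end{remark}

\section{The strictly convex case}
\label{convex}

Under strict convexity, subsequences depending on $t$ are no longer needed.

\begin{theorem}
In the situation of Theorem \ref{mainthm}, assume that $W(x,\cdot)$ is strictly convex for a.e.\ $x$. In case {\rm(F)}, assume also that
$-F(t,x,\cdot)$ is strictly convex and that $-G(t,x,\cdot)$ is convex. Then, along the subsequence of Theorem \ref{mainthm} and for every
$t\in[0,T]$,
$$
\D u_n(t)\to\D u(t)\quad\text{strongly in }L^p(\Om),
$$
and in case {\rm(F)} also $u_n(t)\to u(t)$ strongly in $L^q(\Om;\R^N)$.
\end{theorem}

\begin{proof}
By \eqref{minimality}, every accumulation point $\tilde u$ of $(u_n(t))$ minimizes $\Eb(t)$ on the affine space $AD(g(t),\Gamma(t))$. By
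strict convexity $\D\tilde u=\D u(t)$, and $\tilde u=u(t)$ in case (F). By \eqref{bulk} and Lemma \ref{power}(b), the convergences in the
statement therefore hold weakly. Each of the integrals forming $\Eb(t)$, taken with its sign, is lower semicontinuous, and their sum
converges; so each of them converges. For a strictly convex integrand with growth and coercivity of order $p$, weak convergence in $L^p$
together with convergence of the integrals implies strong convergence in $L^p$ \cite{V}. We apply this to $W$ and, with exponent $q$, to
$-F$.
\end{proof}

\end{document}
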